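\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ti}[1]{\tilde{#1}}

\begin{document}

\title{Nonnegative scalar curvature and aspherical ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C21; Secondary 53A10, 53C27, 53C35}

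\begin{abstract}
We prove in every dimension that $N\times[0,\infty)$ has no complete metric with nonnegative scalar curvature if the closed aspherical manifold $N$ fibers over a negatively curved manifold, or a locally symmetric manifold of non-compact type, with hyperspherical fiber. It is enough that one piece of $N$ fibers over a suitable cusped base. In particular, a question of Gromov on the products $Y\times\R^2$ is answered for all closed nonpositively curved locally symmetric $Y$.

We deduce that no finite-volume locally symmetric manifold of $\Q$-rank two has a complete metric with nonnegative scalar curvature. This settles the non-uniform case left open by the theorem of Block and Weinberger.
\end{abstract}

\maketitle

\section{Introduction}

The sign of the scalar curvature is a very weak constraint on a Riemannian metric, and it is an old problem to find out how much topology it can nevertheless detect. For closed manifolds the classical tools are the minimal hypersurfaces of Schoen and Yau \cite{SY79} and the twisted Dirac operators of Gromov and Lawson \cite{GL80,GL83}. The latter rule out positive scalar curvature on every closed manifold of nonpositive sectional curvature. A recent preprint \cite{OAI26} extends this to all closed aspherical manifolds.

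For complete metrics on open manifolds it matters whether the positivity is uniform. If $Y$ is closed and nonpositively curved, then $Y\times\R$ has no complete metric of positive scalar curvature, and $Y\times\R^2$ has none of uniformly positive scalar curvature \cite{GL83}. Without uniformity the second statement fails for tori, because the plane has complete metrics of positive curvature. Gromov \cite{Gro18} asked whether every product $Y\times\R^2$ has a complete metric with nonnegative scalar curvature, and singled out negatively curved $Y$ as a test. This leads to the following

\begin{question}\label{Q: ends}
For which closed aspherical manifolds $N$ does the end $N\times[0,\infty)$ have a complete metric with nonnegative scalar curvature?
\end{question}

The same gap appears for locally symmetric spaces. Block and Weinberger \cite{BW99} proved that an irreducible finite-volume locally symmetric manifold of non-compact type has a complete metric of \emph{uniformly} positive scalar curvature exactly when its $\Q$-rank is at least three (see also \cite{Cha01}). In $\Q$-rank at most one the obstructions of \cite{GL83} need no uniformity. In $\Q$-rank two the manifold is covered by a product $Y\times\R^2$, and these results leave open

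\begin{question}\label{Q: rank two}
Can a finite-volume locally symmetric manifold of $\Q$-rank two have a complete metric with positive scalar curvature?
\end{question}

The obstructions that we know of for Question \ref{Q: ends} concern three-dimensional ends. Chodosh, Lai and Xu \cite{CLX} excluded surfaces $N$ of genus at least two under bounded geometry, and Lott \cite{Lot26} did so under a bound on area growth. Open $3$-manifolds with complete metrics of positive scalar curvature have since been classified (see \cite{Cl26} and its references). In higher dimensions Lott \cite{Lot26} constructed positive scalar curvature on the end when $N$ is a circle bundle over a manifold of nonnegative scalar curvature. He left undecided the $3$-manifolds $N$ modeled on $\mathbb H^3$, $\mathbb H^2\times\R$, $\widetilde{\mathrm{SL}_2}$ and $\mathrm{Sol}$.

To state our result, call a closed connected aspherical manifold $F$ \emph{hyperspherical} if, for every $\varepsilon>0$, its universal cover has an $\varepsilon$-Lipschitz map to the unit sphere of the same dimension that is constant outside a compact set and has non-zero degree. A point is allowed. Nonpositively curved manifolds are hyperspherical. So is the total space of a bundle with hyperspherical base and fiber: choose the map on the base first, and then a much more contracting one on the fiber. In particular nilmanifolds are hyperspherical.

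\begin{definition}\label{Defn: base}
An \emph{admissible base} is a manifold of one of two kinds.
\begin{itemize}
\item (Closed.) A closed connected manifold $\Lambda\backslash X$ of dimension at least two that is negatively curved or locally symmetric of non-compact type.
\item (Cusped.) A compact quotient $\Lambda\backslash Z$ of the following form. The space $X$ is symmetric of non-compact type, and each irreducible factor has rank one or root system of type $A$. The group $\Lambda$ is discrete and torsion-free, and preserves the factors and the types of vertices at infinity. The set $Z\subset X$ is the complement of an invariant, locally finite family of open horoballs with disjoint closures. Each horoball is centered in a closed Weyl chamber at infinity that is fixed by its stabilizer.
\end{itemize}
\end{definition}

The compact core of any non-compact finite-volume manifold of real rank one is a cusped admissible base.

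\begin{theorem}\label{Thm: main}
Let $N$ be a closed aspherical manifold. Suppose that $N$ contains a compact submanifold $P$ of codimension zero, with empty or $\pi_1$-injective boundary, which is a fiber bundle over an admissible base with hyperspherical fiber. Then $N\times[0,\infty)$ admits no complete metric with nonnegative scalar curvature.
\end{theorem}

There is no restriction on the dimension or on the geometry at infinity. The fiber may be arbitrarily twisted, and the simplicial volume of $N$ may vanish. For Gromov's products we obtain

\begin{corollary}\label{Cor: products}
If $Y$ fibers over a closed admissible base with hyperspherical fiber, then no complete metric on $Y\times\R^2$ has nonnegative scalar curvature outside a compact set. For a closed nonpositively curved locally symmetric manifold $Y$, the product $Y\times\R^2$ has a complete metric with nonnegative scalar curvature if and only if $Y$ is flat.
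\end{corollary}

The cusped case of Theorem \ref{Thm: main} allows us to answer Question \ref{Q: rank two} in full.

\begin{theorem}\label{Thm: rank two}
A finite-volume locally symmetric manifold of non-compact type and $\Q$-rank two, reducible or not, admits no complete metric with nonnegative scalar curvature.
\end{theorem}

So the word ``uniformly'' can be removed from the theorem of Block and Weinberger.

\begin{remark}
We do not answer Question \ref{Q: ends} for all $N$. After passing to finite covers, Theorem \ref{Thm: main} excludes the first three geometries in Lott's list, but it says nothing about $\mathrm{Sol}$. We also do not know whether non-amenability of $\pi_1(N)$ alone is an obstruction.
\end{remark}

\subsection{Outline of the proof}
\subsubsection{On the proof of Theorem \ref{Thm: main}}
The metric $dr^2+\sum r^{2p_i}d\theta_i^2$ has scalar curvature $r^{-2}\big(1-(1-\sum p_i)^2-\sum p_i^2\big)$. If this is nonnegative, then $\sum p_i^2\le1$, so two directions cannot both grow linearly. On the other hand, a hyperbolic base must grow linearly in all its directions for its negative curvature to decay quadratically. Our task is to make sense of both statements for an arbitrary metric.

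Fix a large length $1/\kappa$ and pass to the cover in which the base is unwrapped. Heat flow gives coordinates $x_1,\dots,x_d$ whose gradients are paid for by a weighted scalar curvature, in the sense of Perelman \cite{Per02}. We slice twice, by $\mu$-bubbles \cite{Gro19} pinned near $x_1=t_1$ and $x_2=t_2$. Varying $t_i$ gives positive Jacobi fields $\varphi_1,\varphi_2$, which play the role of $r^{p_1},r^{p_2}$. (Monotone families and their Jacobi fields are familiar from generic regularity \cite{HS85,CMS23}.) A third function $u$ corrects for the non-compactness of the cover. Put $\psi=\log(u\varphi_1\varphi_2)$. The second slice has three properties:
\begin{itemize}
\item its weighted scalar curvature is at least $\frac3{10}|\nabla\psi|^2-O(\kappa^2)$;
\item there is additional curvature, much larger than $\kappa^2$, where $e^\psi\ll\kappa^{-2}$;
\item the integral of $e^\psi$ near the boundary of the end is bounded.
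\end{itemize}
The last property is where the base is used: it follows from volume bounds for straight simplices.

Since $0.53^2<\frac3{10}$, the first property lets us use $e^{-0.53\psi}$ as a potential for the Dirac operator, in the manner of \cite{CZ24,WXY24}. Since $2\cdot0.53>1$, this potential drops below $\kappa$ before the additional curvature runs out, and so it can be made to change sign. The resulting operator is invertible but has non-zero index.

In high dimensions the two slices may be singular. We use weights that blow up on the singular sets, an idea from \cite{BHHSZ,BrW26,BZ26}, but we do not change the metric. The singular sets miss the zero set of the remaining components of the potential, and these components push them to infinity.

\subsubsection{On the proof of Theorem \ref{Thm: rank two}}
If the minimal rational parabolic subgroups are non-amenable, a cover of the manifold falls under Corollary \ref{Cor: products}. Otherwise a face of the Borel--Serre boundary fibers over a cusped admissible base.

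\bigskip

Section \ref{Sec: prelim} fixes notation and collects the tools. Theorem \ref{Thm: main} is proved in Section \ref{Sec: main}, and the other two results in Section \ref{Sec: applications}. Appendix \ref{App} bounds the volumes of simplices in symmetric cones.

\section{Preliminaries}\label{Sec: prelim}

\subsection{Set-up and notations}
Let $N$ and $P$ be as in Theorem \ref{Thm: main}, with fiber $F$ and base of dimension $d\ge2$. Suppose that $g$ is a complete metric on $M=N\times[0,\infty)$ with scalar curvature $R\ge0$, and let $r$ be the second coordinate. After multiplying by a flat $2$-torus we may assume $n=\dim M\ge5$ and $\dim F>0$. If the base is closed, we put $Z=X$ and pass to a finite cover so that $\Lambda$ preserves factors and types. Write
\[
\Gamma=\pi_1(N),\qquad A=\pi_1(F),\qquad \hat N=A\backslash\ti N,
\]
where $\ti N$ is the universal cover, and let $\ti M$, $\hat M$ be the corresponding covers of $M$. The letter $\kappa\in(0,1)$ denotes a small parameter. Constants $c,C>0$ do not depend on $\kappa$.

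The scalar curvature of a manifold with weight $e^f$ is $R_f=R-2\Delta f-|\nabla f|^2$. Integration by parts gives, for compactly supported $\chi$,
\begin{equation}\label{Eq: ground}
\int 4|\nabla\chi|^2+R\chi^2\ge\int R_f\chi^2 .
\end{equation}

\subsection{Hulls and labels}
Write $X=\prod X_i$, where each factor is of one of the three kinds below. For $y\in X_i$, and $z$ a point or an \emph{ideal point} of $X_i$, we define a vector $\ell_y(z)$ in a space of dimension $\dim X_i$ that depends only on $y$.
\begin{itemize}
\item[(a)] $X_i$ has pinched negative curvature. The ideal points form the visual boundary. We let $\ell_y(z)=\exp_y^{-1}z$, or the unit vector toward $z$ if $z$ is ideal.
\item[(b)] $X_i$ has root system $A_q$ with $q\ge2$. Then $X_i$ is the space of rays in the symmetric cone of a simple Euclidean Jordan algebra $\mathbb V$ \cite{FK94}. The ideal points are the rays of rank one, and each Weyl chamber at infinity has exactly one such vertex. We let $\ell_y(z)$ be the class in $\mathbb V/\R y$ of a representative of $z$, of determinant one if $z\in X_i$.
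\item[(c)] $X_i$ is any other irreducible symmetric space of higher rank. This occurs only for closed bases, and there are no ideal points. Let $B_z$ be the average of the Busemann functions against the Patterson--Sullivan measure at $z$, as in \cite{LS06}. It is proper, has positive definite Hessian, and is minimal at $z$. We let $\ell_y(z)=-\nabla B_z(y)$.
\end{itemize}
For a set $E$ of points and ideal points put $\Hull(E)=\{y\in X_i:0\in\conv\ell_y(E)\}$. This construction commutes with type-preserving isometries.

\begin{lemma}\label{Lem: hull}
\begin{itemize}
\item[(i)] On $X_i$ the map $\ell_y$ vanishes only at $y$, and this zero is regular.
\item[(ii)] If $E$ is finite, then $\Vol\Hull(E)$ is bounded in terms of $X_i$ and $|E|$. If $E$ is the union of a compact subset of $X_i$ and finitely many ideal points, then $\Vol\Hull(E)<\infty$.
\item[(iii)] If $\xi$ is ideal, then $\Hull\{z,\xi\}$ lies on the geodesic from $z$ to $\xi$, and is empty if there is no such geodesic.
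\end{itemize}
\end{lemma}
\begin{proof}
Parts (i) and (iii) are immediate. In case (c) one differentiates $\ell_y(y)=0$. In case (b) the geodesic from $z\in X_i$ is $z+t\xi$, and two ideal points span only boundary rays.

In case (a), $\Hull(E)$ lies in the convex hull of $E$. Bowditch \cite{Bow94} proved that the convex hull of $k$ points, ideal or not, has volume at most $Ck$. In case (b), $\Hull(E)$ is the projective convex hull, and the bound is Proposition \ref{Prop: cone}. In both cases a compact set lies in the convex hull of finitely many points.

In case (c), by Carath\'eodory's theorem, $\Hull(E)$ is a union of barycentrically straightened simplices of top dimension with vertices in $E$. Their Jacobians are uniformly bounded by Lafont and Schmidt \cite{LS06}, whose proof rests on the estimate of Connell and Farb \cite{CF03}. (Their theorem excludes only $\mathbb H^2$ and $\mathrm{SL}_3(\R)/\mathrm{SO}(3)$, which fall under (a) and (b).) The hull of a compact set is bounded, since the functions $B_z$ are then uniformly proper.
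\end{proof}

On $X$ we define $\ell_y$ factor by factor, and identify its target with $\R^d$.

\begin{proposition}\label{Prop: labels}
There is a ball $B_0\subset X$ and a family of continuous maps $\ell^y:\hat N\to\R^d$, $y\in B_0$, with the following properties. We regard $\ell^y$ also as a map on $\ti N$, and choose $y$ uniformly at random.
\begin{itemize}
\item[(L1)] For every compact $E\subset\ti N$, almost surely only finitely many cosets $A\gamma$ have $0\in\conv\ell^y(\gamma E)$.
\item[(L2)] For all $p_0,\dots,p_d\in\ti N$, the expected number of cosets $A\gamma$ with $0\in\conv\{\ell^y(\gamma p_j)\}_{j}$ is at most $C$.
\item[(L3)] The zero set of $\ell^y$ is a fiber $F$, and it is cut out transversally.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\ti P\subset\ti N$ be the lift of $P$ stabilized by $\pi_1(P)$, and $\pi:\ti P\to Z$ the projection. The lifts of $\partial P$ cut $\ti N$ into a tree of pieces. Each component $e$ of $\partial\ti P$ lies over a horosphere and bounds a component of $\ti N-\ti P$, which we call its \emph{branch}. The group $A$ preserves every branch. Choose the chambers of the horoballs equivariantly, and let $\xi(e)$ be the tuple of ideal vertices of the chamber of $e$.

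Let $\sigma:Z\to[0,1]$ be continuous and $\Lambda$-invariant, equal to $0$ on $\partial Z$ and to $1$ outside slightly larger disjoint horoballs. Let $B_0$ be a small ball outside these, disjoint from its translates. For $p\in\ti P$ and $z=\pi(p)$ put
\[
\ell^y(p)=\sigma(z)\,\ell_y(z)+(1-\sigma(z))\,\ell_y(\xi(e)),
\]
where $e$ corresponds to the enlarged horoball containing $z$, if there is one. On the branch of $e$ put $\ell^y=\ell_y(\xi(e))\neq0$.

Suppose $\ell^y(p)=0$ and $\sigma(z)<1$. By Lemma \ref{Lem: hull}(iii), $y$ lies in the Weyl sector from $z$ toward the chamber of $e$. Chambers have diameter at most $\pi/2$, so this sector stays in the enlarged horoball. This contradicts the choice of $B_0$, and (L3) follows from Lemma \ref{Lem: hull}(i).

For (L2), group the cosets according to the lift $P'=\gamma^{-1}\ti P$ of $P$. The cosets in one group are parametrized by $\lambda\in\Lambda$. For them the condition in (L2) implies $\lambda^{-1}y\in\prod\Hull(E_i)$, where each $E_i$ has at most $2d+2$ elements and does not depend on $\lambda$. The group therefore contributes at most $\prod\Vol\Hull(E_i)/\Vol B_0\le C$ to the expectation. If all $p_j$ lie in at most two branches of $P'$, it contributes zero by Lemma \ref{Lem: hull}(iii). At most $d+1$ lifts contain some $p_j$, and at most $d-1$ others separate the $p_j$ into three or more branches. This proves (L2).

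For (L1) we may assume $E$ connected. If $P'$ misses $E$, then $\ell^y$ is a non-zero constant on $\gamma E$. Each of the finitely many other groups has finite expected contribution, by Lemma \ref{Lem: hull}(ii).
\end{proof}

\subsection{Coordinates and weight functions}
Fix $r_*>10$, and let $M_*$, $\hat M_*$, $\ti M_*$ be the regions $\{r\le r_*\}$. We extend $\ell^y$ independently of $r$.

\begin{proposition}\label{Prop: coordinates}
For every $s>0$ there are $y\in B_0$, a number $L\geq1$, and smooth functions $x=(x_1,\dots,x_d)$, $u>0$, $\rho\ge0$ and $f$ on $\hat M_*$ such that
\begin{itemize}
\item[(i)] $x$ is proper and $|\nabla x_j|\le L$. On the boundary of any large compact domain in a level $\hat N\times\{r_0\}$, $0<r_0<r_*$, the maps $x$ and $\ell^y$ are homotopic in $\R^d-\{0\}$;
\item[(ii)] $\int_{\{r\le5\}}u\le C(s)$, where $C(s)$ is independent of $\kappa$ and $r_*$;
\item[(iii)] $\rho=1$ on $\{|x|_\infty\le s\}$, and
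\[
R_f\ge\tfrac9{10}|\nabla\log u|^2+4\sum_j|\nabla x_j|^2+\frac{\kappa^2\rho}{u}-2\kappa^2 .
\]
\end{itemize}
\end{proposition}
\begin{proof}
Take $y$ for which (L1) holds for all compact sets, and write $\ell=\ell^y$. A further condition on $y$ is imposed in Step 4.

\medskip\noindent{\bf Step 1.} Depth.

For a probability measure $\nu$ on $\ti M_*$ and $\lambda\in\R^d$ let $\nu[\lambda]=\nu\{\langle\ell,\lambda\rangle\ge0\}$. The \emph{depth} $D(\nu)=\inf_\lambda\nu[\lambda]$ is the half-space depth of the origin, as used in statistics. Put
\[
b_j^\pm(\nu)=\inf\{\nu[\lambda]:\lambda_1=\dots=\lambda_{j-1}=0,\ \lambda_j=\pm1\}.
\]
We claim that
\begin{equation}\label{Eq: depth}
b_j^+\le Tb_j^-\ \text{ and }\ b_j^-\le Tb_j^+\ \text{ for all }j\quad\Longrightarrow\quad D\ge(1+T)^{-d}.
\end{equation}
Let $D_j$ be the infimum of $\nu[\lambda]$ over $\lambda_1=\dots=\lambda_{j-1}=0$. Then $D_1=D$, $D_{d+1}=1$ and $D_j=\min\{b_j^+,b_j^-,D_{j+1}\}$. Since $\nu[\lambda+\lambda']\le\nu[\lambda]+\nu[\lambda']$, we have $D_{j+1}\le b_j^++b_j^-$. Hence $D_{j+1}\le(1+T)D_j$, which gives the claim.

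\medskip\noindent{\bf Step 2.} The coordinates.

Let $P_t$ be the Neumann heat semigroup of $\ti M_*$, and define probability measures
\[
\nu_p=\int_1^\infty\kappa^2e^{-\kappa^2(t-1)}P_t(p,\cdot)\,dt .
\]
They have positive densities and satisfy $\nu_{\gamma p}=\gamma_*\nu_p$. By (L3), $D(\nu_p)>0$. Each function $b(p)=\nu_p[\lambda]$ satisfies $P_tb\le e^{\kappa^2t}b$. Since $M_*$ is compact, the parabolic Harnack inequality and gradient estimate give $|\nabla P_th|\le C_{t_0}P_{t+1}h$ for $h\ge0$ and $t\ge t_0$, with a constant depending on $M_*$. So $\log b$ is Lipschitz, uniformly in $\lambda$. Both properties pass to the infima $b_j^\pm(p)=b_j^\pm(\nu_p)$.

For small $t_0>0$ the smooth $A$-invariant functions $\ti b_j^\pm=P_{t_0}b_j^\pm$ therefore satisfy
\[
\tfrac12b_j^\pm\le\ti b_j^\pm\le2b_j^\pm,\qquad\Delta\ti b_j^\pm\le\kappa^2\ti b_j^\pm,\qquad\sup|\nabla\log\ti b_j^\pm|<\infty .
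\]
Define $x_j=(160d)^{-1/2}\log(\ti b_j^+/\ti b_j^-)$.

\medskip\noindent{\bf Step 3.} Proof of (i).

Given $\varepsilon>0$, choose a compact set $E$ that contains the unit neighborhood of a fundamental domain and has $\nu_p(E)\ge1-\varepsilon$ for $p$ in that domain. By (L1), $\ell(\gamma E)$ lies in an open half-space for all but finitely many $A\gamma$. So outside a compact subset of $\hat M_*$ we have $D(\nu)\le\varepsilon$ for every convex combination $\nu$ of $\nu_p$ and a probability measure on the unit ball at $p$. By \eqref{Eq: depth}, $x$ is proper.

Now work on the boundary of a large compact domain in a level. Let $\sigma_p$ be the normalized volume measure on a ball of fixed small radius at $p$, and put $v(\nu)=(b_j^+(\nu)-b_j^-(\nu))_j$. By \eqref{Eq: depth} with $T=1$, $v$ does not vanish on the segment from $\nu_p$ to $\sigma_p$. If $\ell_j(p)$ is a coordinate of $\ell(p)$ of largest modulus, then $\ell_j$ has constant sign on the small ball, so $v_j(\sigma_p)\ell_j(p)\ge0$. Hence $v(\sigma_p)$ is never a negative multiple of $\ell(p)$. Finally, a large coordinate $x_j(p)$ has the same sign as $v_j(\nu_p)$. Linear homotopies now join $x$ to $v(\nu_p)$, then to $v(\sigma_p)$, then to $\ell$.

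\medskip\noindent{\bf Step 4.} The function $u$.

By \eqref{Eq: depth} there is $D_0=D_0(s,d)>0$ with $D(\nu_p)\ge2D_0$ on $\{|x|_\infty\le s\}$. This set is compact, and non-empty by (i) and (L3). Choose $\rho\in C_c^\infty(\hat M_*,[0,1])$ equal to $1$ there and supported in $\{D(\nu_p)>D_0\}$. Let $\mathcal R=\kappa^2(\kappa^2-\Delta)^{-1}$ with Neumann conditions, and $u=\mathcal R\rho$.

The $\varepsilon$-net theorem \cite{HW87} gives $q=q(d,D_0)$ such that $q$ independent samples from any measure on $\R^d$ meet all half-spaces of measure at least $D_0$ with probability at least $1/2$. If $D(\nu)\ge D_0$, the labels of $q$ samples from $\nu$ thus have $0$ in their convex hull with probability at least $1/2$. By Carath\'eodory's theorem the same holds for $d+1$ samples with probability at least $c(s)$. Integrating (L2) against $\nu_p^{\otimes(d+1)}$, we find that
\[
m_y(p)=\#\{A\gamma:D(\nu_{\gamma p})\ge D_0\}
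\]
has expectation at most $C(s)$ for every $p\in M_*$. Since $\mathcal R$ is symmetric and preserves integrals,
\[
\int_{\hat M_*\cap\{r\le5\}}u\le\int_{M_*}m_y\,\mathcal R\mathbf 1_{\{r\le5\}},
\]
and the right side has expectation at most $C(s)\Vol(M\cap\{r\le5\})$. Choose $y$ for which it is at most twice this number. This gives (ii).

\medskip\noindent{\bf Step 5.} The weight.

Let $f=\frac9{10}\log u+\frac1{20d}\sum_{j,\pm}\log\ti b_j^\pm$. This is a convex combination $\sum\alpha_if_i$ of functions with $-\Delta f_i\ge|\nabla f_i|^2-\kappa^2$, and $\log u$ has the extra term $\kappa^2\rho/u$. As $R\ge0$ and $|\nabla f|^2\le\sum\alpha_i|\nabla f_i|^2$, we get $R_f\ge\sum\alpha_i|\nabla f_i|^2+\kappa^2\rho/u-2\kappa^2$. This implies (iii).
\end{proof}

\subsection{Monotone families of $\mu$-bubbles}
A $\mu$-bubble in an open set $U$ is a minimizer $\Omega\subset U$ of $\int_{\partial\Omega\cap U}e^f-\int_\Omega he^f$, where $f$ and $h$ are smooth on $\overline U$. We use the interior regularity theory for almost minimizing boundaries \cite{Mag12}. In a $k$-manifold, compact parts of the singular set have upper Minkowski dimension at most $k-8$; see \cite[Theorem 5.8]{CN13} and \cite[Theorem 3.34]{BrW26}.

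\begin{lemma}\label{Lem: slicing}
Given $\kappa$ and $L$, there is $s_0$ with the following property. Let $f$ and $x$ be smooth functions on a Riemannian manifold, with $|\nabla x|\le L$. Let $U$ be open and precompact, $\mathcal K\subset U$ compact, and $v\ge0$ continuous. Then there are $t\in(0,1)$, a $\mu$-bubble $\Omega\subset U$, and a smooth function $\varphi>0$ on the regular part $\Sigma$ of $\partial\Omega\cap U$ such that
\begin{itemize}
\item[(i)] $\Omega$ contains a neighborhood of $\mathcal K\cap\{x\le-s_0\}$ and misses a neighborhood of $\mathcal K\cap\{x\ge s_0\}$;
\item[(ii)] $\int_\Sigma\varphi v\le1+\int_Uv$;
\item[(iii)] with $\II$ the second fundamental form of $\Sigma$,
\[
R^\Sigma_{f+\log\varphi}\ge R_f+|\nabla\log\varphi|^2+|\II|^2+\frac{2\kappa}\varphi+\frac{\kappa^2}2(x-t)^2-4|\nabla x|^2-\kappa^2 .
\]
\end{itemize}
\end{lemma}
\begin{proof}
The odd solution of $\beta'=\sqrt{\kappa^2+\beta^2}+\beta^2/(8L)$ blows up at a finite time, which we call $s_0-2$. Where $|\beta|$ exceeds a large number $E$, lower $\beta'$, keeping $\beta'\ge\kappa$, so that $\beta$ is defined on $\R$. For $h_t=\beta(t-x)$ we have
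\begin{equation}\label{Eq: profile}
h_t^2-2|\nabla h_t|\ge\tfrac12h_t^2-4|\nabla x|^2-\kappa^2,\qquad|h_t|\ge\kappa|x-t| .
\end{equation}
Let $\Omega_t$ be a minimizer for $h_t$, $t\in(0,1)$. A small ball centered in $\mathcal K$ carries a vector field of length at most one that extends its unit normal and has bounded weighted divergence. If $h_t$ exceeds that bound on the ball, then adding the ball to $\Omega_t$ lowers the functional unless it is already contained in $\Omega_t$. The same argument applies to the complement. So (i) holds once $E$ is large.

Since $\partial_th_t>0$, comparison with unions and intersections gives $\Omega_t\subset\Omega_{t'}$ for $t<t'$. Put $v'=v+1/(1+\Vol U)$. The monotone function $t\mapsto\int_{\Omega_t}v'$ is differentiable at some $t$ with derivative at most $\int_Uv'$. Take $\Omega=\Omega_t$. As $t'\downarrow t$ we have $\Omega_{t'}\to\Omega$ in $L^1$. Over compact subsets of $\Sigma$, the boundaries $\partial\Omega_{t'}$ are then graphs of functions $\phi_{t'}\ge0$ that tend smoothly to zero.

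The quotients $\phi_{t'}/(t'-t)$ are locally bounded in $L^1$, and they solve linear elliptic equations with converging coefficients and right sides. So a subsequence converges smoothly to a function $\varphi\ge0$ that satisfies (ii) and
\[
-\Delta\varphi-\nabla f\cdot\nabla\varphi-\big(|\II|^2+\Ric(\mathbf n,\mathbf n)-\nabla^2f(\mathbf n,\mathbf n)+\partial_{\mathbf n}h_t\big)\varphi=\beta'(t-x),
\]
where $\mathbf n$ is the outer normal. The right side is positive, so $\varphi>0$. The Gauss equation and $H+\partial_{\mathbf n}f=h_t$ now give
\[
R^\Sigma_{f+\log\varphi}=R_f+|\nabla\log\varphi|^2+|\II|^2+h_t^2+2\partial_{\mathbf n}h_t+2\beta'(t-x)/\varphi .
\]
With \eqref{Eq: profile} this proves (iii).
\end{proof}

\subsection{Weights near the singular set}
The next construction follows the one in \cite{BrW26}.

\begin{lemma}\label{Lem: singular}
In Lemma \ref{Lem: slicing}, let $S$ be the set of singular points in $\mathcal K$. Given a neighborhood $O$ of $S$ and $E>0$, there is a smooth function $w\ge0$ on a neighborhood of $\Sigma\cap\mathcal K$ in $\Sigma$ with the following properties on $\Sigma\cap\mathcal K$. It is less than $1$ outside $O$, it is at least a positive multiple of $\dist(\cdot,S)^{-9/2}$, and for $\zeta=\log(1+w)$,
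\[
R^\Sigma_{f+\log\varphi+\zeta/11}\ge R^\Sigma_{f+\log\varphi}-\tfrac1{10}|\nabla\log\varphi|^2+\tfrac1{11}|\nabla\zeta|^2+E\,\mathbf 1_{\{w\ge1\}}-\kappa^2 .
\]
\end{lemma}
\begin{proof}
If $S=\emptyset$, take $w=0$. Otherwise the ambient dimension $k$ is at least $8$. Embed a neighborhood of $\mathcal K$ isometrically in a Euclidean space, in which $\Sigma$ has bounded mean curvature. Let $\alpha=k-\frac{13}4$, let $\varrho_p$ be the Euclidean distance from $p$, and let $\mathcal L=-\Delta-\nabla f\cdot\nabla$ on $\Sigma$. Then
\[
\mathcal L\varrho_p^{-\alpha}\ge\tfrac\alpha4\varrho_p^{-\alpha-2}-C'\varrho_p^{-\alpha-1}\ge11E\varrho_p^{-\alpha}-C''
\]
with constants independent of $p\in S$. Choose $2^{-j}$-dense sets $S^{(j)}\subset S$ with $O(2^{j(k-8+1/8)})$ points, and put
\[
w=\varepsilon\sum_{j\ge0}2^{-j(k-8+1/4)}\sum_{p\in S^{(j)}}\varrho_p^{-\alpha}.
\]
The coefficients are summable. The terms with $2^{-j}\approx\dist(\cdot,S)$ give the lower bound. For small $\varepsilon$ we have $w<1$ outside $O$ and $\mathcal Lw\ge11Ew-\kappa^2$. Adding $\zeta/11$ to the weight changes the curvature by
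\[
\tfrac{21}{121}|\nabla\zeta|^2-\tfrac2{11}\nabla\log\varphi\cdot\nabla\zeta+\tfrac2{11}\,\frac{\mathcal Lw}{1+w}.
\]
The middle term is at least $-\frac1{10}|\nabla\log\varphi|^2-\frac{10}{121}|\nabla\zeta|^2$, and the lemma follows.
\end{proof}

\subsection{An index inequality}
We write $|d\Psi|_*$ for the trace norm of a differential.

\begin{lemma}\label{Lem: index}
Let $\Xi$ be a spin Riemannian $k$-manifold, possibly incomplete. Let $\Psi:\Xi\to\R^k$ be locally Lipschitz, with zero set in a compact set $\mathcal C$ and with non-zero degree over $0$. Suppose that the closed $400$-neighborhood of $\mathcal C$ in the metric $|\Psi|^2g$ is compact. Put
\[
\mathcal V=\inf_\mu\big(0.99\,\mu^2|\Psi|^2-2\mu|d\Psi|_*\big),
\]
where $\mu=1$ on $\mathcal C$, and $\mu$ ranges over $[1,\infty)$ elsewhere. Then there are $\delta=\delta(k)>0$ and a non-zero compactly supported $\chi\in H^1(\Xi)$ with
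\[
\int_\Xi(4+\delta)|\nabla\chi|^2+(R+\mathcal V)\chi^2\le0 .
\]
\end{lemma}
\begin{proof}
Let $\varepsilon=1/400$, and let $\mathcal N$ be the neighborhood in the statement. Take a compact domain with $\mathcal N$ in its interior and attach cylindrical ends. Extend $\Psi$ without new zeros, so that it is translation invariant far out. Let $\sigma$ be the $|\Psi|^2g$-distance from $\mathcal C$, and $\mu=\min\{T,(1-\varepsilon\sigma)_+^{-1}\}$ with $T$ large. Then $\mu=T$ outside $\mathcal N$, and
\begin{equation}\label{Eq: mu}
|d(\mu\Psi)|_*\le\mu|d\Psi|_*+\varepsilon\mu^2|\Psi|^2 .
\end{equation}

On the graded spinor bundle of $T\Xi\oplus\R^k$ consider $\mathcal D+\frac t2\,\mathsf c(\mu\Psi)$. Here $\mathcal D$ is the Dirac operator, and $\mathsf c$ is the symmetric Clifford action of $\R^k$, which anticommutes with that of $T\Xi$. For $t\ge1$ the square of this operator is uniformly positive outside $\mathcal N$. So it is Fredholm with index independent of $t$. Localization at the zeros as $t\to\infty$ shows that the index is $\pm\deg\Psi$ (compare \cite{WXY24}). Hence there is a non-zero $L^2$ solution $\phi$ for $t=1$, and the Lichnerowicz formula gives
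\[
\int4|\nabla\phi|^2+\big(R+\mu^2|\Psi|^2-2|d(\mu\Psi)|_*\big)|\phi|^2\le0 .
\]
For a unit vector $e$ we have $|\nabla_e\phi|\le|\mathcal D\phi|+\sqrt{k-1}\,(|\nabla\phi|^2-|\nabla_e\phi|^2)^{1/2}$. By Cauchy--Schwarz and $|\mathcal D\phi|=\frac12\mu|\Psi||\phi|$,
\[
(4+\delta)\big|\nabla|\phi|\big|^2\le4|\nabla\phi|^2+\varepsilon\mu^2|\Psi|^2|\phi|^2,\qquad\delta=\frac4{k-1+1/\varepsilon}.
\]
With \eqref{Eq: mu} this gives the desired inequality for $|\phi|$, with the potential $0.99\mu^2|\Psi|^2-2\mu|d\Psi|_*$ and a spare term $\varepsilon\mu^2|\Psi|^2|\phi|^2$.

Choose $\eta_1^2+\eta_2^2=1$ independently of $T$, with $\eta_1$ supported in the compact domain and $\eta_2=0$ near $\mathcal N$. For large $T$ the spare term absorbs the localization error, and the quadratic form is positive definite outside $\mathcal N$. So $\chi=\eta_1|\phi|$ is as required.
\end{proof}

\section{Proof of Theorem \ref{Thm: main}}\label{Sec: main}

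\subsection{Dimension reduction}
Put $K=1000n$, and fix $H_0\ge1$ with $H_0\dist(\{r=1\},\{r=2\})>800$. Let $\kappa$ be small. By completeness there is a compactly supported smooth $\tau:M\to[0,1]$ with $\tau=1$ on $\{r\le5\}$ and $|\nabla\tau|\le\kappa^2/H_0$. Choose $r_*>10$ so that $\{r\ge r_*-1\}$ has distance more than $400/\kappa$ from the support of $\tau$.

Apply Proposition \ref{Prop: coordinates} with $s=K^2+2$, and take $s_0$ from Lemma \ref{Lem: slicing}. Let $s_1=s_0+s+401L/\kappa$, and define compact sets
\[
Q_i=\{|x|_\infty\le s_1+i,\ 1-\tfrac i4\le r\le r_*-1+\tfrac i4\}\subset\hat M_*,\qquad i=0,1,2 .
\]

The inclusion $F\subset\hat M$ is a homotopy equivalence. A smooth homotopy inverse lifts to a map to $\ti F$ that is proper and Lipschitz over $Q_2$. Compose it with a sufficiently contracting map to the sphere and a rescaled chart. We obtain functions $z=(z_1,\dots,z_{n-1-d})$ with $|\nabla z_i|\le\kappa$, defined near a compact set $\ti Q=\{|z|_\infty\le s_1\}$ in the preimage of $Q_2$ in $\ti M$. By Proposition \ref{Prop: coordinates}(i) and (L3), a regular fiber of $x$ in a level of $r$ is framed cobordant to $F$. Hence
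\begin{equation}\label{Eq: degree}
(x,z,r)\text{ has non-zero degree on $\ti Q$ over the interior of its box.}
\end{equation}
Put $\Theta=(x_3,\dots,x_d,z):\ti Q\to\R^{n-3}$. Let $\omega=\omega(r)\in[0,1]$ be a cutoff equal to $1$ for $r\le4$ and $0$ for $r\ge5$.

\medskip\noindent{\bf Step 1.} The first slice.

Apply Lemma \ref{Lem: slicing} in $\hat M$ to $f$ and $x_1$, with $U$ the interior of $Q_2$, $\mathcal K=Q_1$ and $v=\omega u$. We get $t_1,\Omega_1,\Sigma_1,\varphi_1$, and a compact singular set $S_1\subset Q_1$. Since $\dim S_1\le n-8<n-3$, the image under $\Theta$ of its lift is a compact null set. So there are a closed ball $\mathcal B$ in the unit ball of $\R^{n-3}$, a neighborhood $O_1$ of $S_1$, and $\epsilon_1>0$ with $\dist(\Theta,\mathcal B)\ge\epsilon_1$ over $O_1$.

Let $B_1=\sup|d\Theta|_*/\epsilon_1$. Apply Lemma \ref{Lem: singular} with $O_1$ and $E=16B_1^2$ to obtain $w_1$ and $\zeta_1$. Put
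\[
f_1=f+\log\varphi_1+\zeta_1/11,\qquad\mu_1=\max\big\{1,\big((1+w_1)/2\big)^{1/4}\big\}.
\]
Then $\mu_1$ grows at least like $\dist(\cdot,S_1)^{-9/8}$. Choose $\delta_1>0$ so small that $\{\dist(\cdot,S_1)\le3\delta_1\}$ lies in $O_1$, and has distance more than $400$ from $O_1^c\cup\{\epsilon_1\mu_1\le K^2\}$ in the metric $(\kappa\epsilon_1\mu_1)^2g$ on $\Sigma_1\cap Q_1$. If $S_1=\emptyset$, then $\mu_1=1$ and all conditions involving $S_1$ are void.

\medskip\noindent{\bf Step 2.} The second slice.

Apply Lemma \ref{Lem: slicing} in $\Sigma_1$ to $f_1$ and $x_2$, with $v=\omega u\varphi_1$ and
\begin{align*}
U&=\Sigma_1\cap\operatorname{int}Q_1\cap\{\dist(\cdot,S_1)>\delta_1\},\\
\mathcal K&=\Sigma_1\cap Q_0\cap\{\dist(\cdot,S_1)\ge2\delta_1\}.
\end{align*}
We get $t_2,\Omega_2,\Sigma_2,\varphi_2$ and $S_2$. As before, we can choose $\theta_0\in\mathcal B$, a neighborhood $O_2$ of $S_2$, and $\epsilon_2>0$ with $|\Theta-\theta_0|\ge\epsilon_2$ over $O_2$. By Sard's theorem we may assume that $(\theta_0,r_0)$ is a regular value of $(\Theta,r)$ on $\ti Q$ and on the lifts of $\Sigma_1$ and $\Sigma_2$, for some $r_0\in(1,2)$.

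Let $B_2=\sup|d\Theta|_*/\epsilon_2+\sup_{\mathcal K}|\nabla\log\mu_1|$. Apply Lemma \ref{Lem: singular} with $O_2$ and $E=16B_2^2$, and define $w_2,\zeta_2,\mu_2$ as in Step 1. Put $f_2=f_1+\log\varphi_2+\zeta_2/11$.

\medskip\noindent{\bf Step 3.} The resulting inequalities.

Let $\psi=\log(u\varphi_1\varphi_2)$. By Proposition \ref{Prop: coordinates}(ii) and Lemma \ref{Lem: slicing}(ii),
\begin{equation}\label{Eq: collar}
\int_{\Sigma_2\cap\{r\le4\}}e^\psi\le C .
\end{equation}
Now add Proposition \ref{Prop: coordinates}(iii), Lemma \ref{Lem: slicing}(iii) and Lemma \ref{Lem: singular}. Each of $\log u$, $\log\varphi_1$, $\log\varphi_2$ contributes $\frac9{10}$ times its squared gradient, and restriction to a submanifold does not increase gradients. So on $\Sigma_2\cap\mathcal K$,
\begin{equation}\label{Eq: curvature}
R_{f_2}\ge\tfrac3{10}|\nabla\psi|^2+\mathcal G+\mathcal P+|\II_1|^2+|\II_2|^2-6\kappa^2,
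\end{equation}
where $\II_i$ is the second fundamental form of the $i$-th slicing, and
\begin{align*}
\mathcal G&=\sum_{j\ge3}|\nabla x_j|^2+\sum_{i=1,2}\Big(\tfrac1{11}|\nabla\zeta_i|^2+16B_i^2\,\mathbf 1_{\{w_i\ge1\}}\Big),\\
\mathcal P&=\frac{\kappa^2\rho}u+\frac{2\kappa}{\varphi_1}+\frac{2\kappa}{\varphi_2}+\frac{\kappa^2}2\sum_{i=1,2}(x_i-t_i)^2 .
\end{align*}

Let $\Xi$ be the part of the lift of $\Sigma_2\cap\operatorname{int}Q_0\cap\{\dist(\cdot,S_1)>2\delta_1\}$ on which $|z|_\infty<s_1$. It has dimension $k=n-2\ge3$. It is spin, because it has trivial normal bundle in the contractible manifold $\ti M$.

\subsection{The potential}
Let $\eta=\eta(r)\in[0,1]$ be equal to $0$ for $r\le2$ and to $1$ for $r\ge3$. On $\Xi$ define
\[
\bar\psi=\big(\psi-\tfrac1{20}\log\tfrac1\kappa\big)_+,\qquad a=\tau H_0\,e^{-0.53\,\eta\bar\psi},
\]
\[
\Phi=\kappa\mu_1\mu_2(\Theta-\theta_0),\qquad h=a-K\kappa,\qquad\Psi=(\Phi,h):\Xi\to\R^k,
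\]
and
\[
\mathcal C=\{a\ge K\kappa/2,\ |\Psi|\le K^2\kappa\}.
\]
The set $\mathcal C$ contains the zeros of $\Psi$, and $|\Psi|\ge K\kappa/2$ outside $\mathcal C$.

\begin{lemma}\label{Lem: hypotheses}
For small $\kappa$, the map $\Psi$ and the set $\mathcal C$ satisfy the hypotheses of Lemma \ref{Lem: index}.
\end{lemma}
\begin{proof}
We check that $\mathcal C$ stays away from each part of the frontier of $\Xi$, at $|\Psi|^2g$-distance more than $400$.
\begin{itemize}
\item The faces $|x_1|=s_1$ and $|x_2|=s_1$ are not reached, by Lemma \ref{Lem: slicing}(i).
\item On $\mathcal C$ we have $|\Theta|_\infty\le K^2+1$. So the faces $|\Theta|_\infty=s_1$ are at $g$-distance more than $400/\kappa$, and $|\Psi|\ge\kappa$ outside $\mathcal C$.
\item The same holds for $r=r_*-1$, as $\mathcal C$ lies over the support of $\tau$.
\item For $r\le2$ we have $h\ge H_0/2$, so the choice of $H_0$ takes care of $r=1$.
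\item Over $O_i$ we have $|\Phi|\ge\kappa\epsilon_i\mu_i$. Hence $S_2$ is infinitely far, and $\{\dist(\cdot,S_1)=2\delta_1\}$ is far enough by the choice of $\delta_1$.
\end{itemize}

The set $\{\Theta=\theta_0\}$ avoids the lifts of $O_1$ and $O_2$. In $\Xi$ it therefore approaches the frontier only near $r=1$, where $h>0$, and near $r=r_*-1$, where $h<0$. So $\Psi$ has the same degree as $(\Theta-\theta_0,r_0-r)$.

Consider the compact surface $\Pi=\{\Theta=\theta_0,\ r=r_0\}$ over $Q_0$. Its boundary lies in the faces $|x_1|=s_1$ and $|x_2|=s_1$, and $(x_1,x_2)$ has non-zero degree on it by \eqref{Eq: degree}. By Lemma \ref{Lem: slicing}(i), the curve in which $\Pi$ meets the lift of $\partial\Omega_1$ is homologous to a level curve of $x_1$, relative to the faces $|x_2|=s_1$. For the same reason, the lift of $\partial\Omega_2$ meets this curve with the same algebraic count as a level set of $x_2$. The degree of $\Psi$ is this count, up to sign, and so it is non-zero.
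\end{proof}

\subsection{Pointwise estimate}
Let $\xi=\xi_0(r)^q$, where $\xi_0\in[0,1]$ is a smooth cutoff equal to $1$ for $r\le3$ and to $0$ for $r\ge4$, and $q=40k$.

\begin{lemma}\label{Lem: pointwise}
For small $\kappa$, the function $\mathcal V$ of Lemma \ref{Lem: index} satisfies
\[
R_{f_2}+\mathcal V\ge\kappa^2+|\II_1|^2+|\II_2|^2+\xi^2(c-C\bar\psi^2)\qquad\text{a.e.\ on }\Xi .
\]
\end{lemma}
\begin{proof}
Let $\mu\ge1$. We first estimate $\Phi$. Where $w_1<1$ and $w_2<1$,
\[
2\mu|d\Phi|_*\le2\mu\kappa\sum_i|\nabla\Theta_i|\le(2n-6)\mu^2\kappa^2+\sum_{j\ge3}|\nabla x_j|^2 .
\]
Elsewhere, let $i$ be the largest index with $w_i\ge1$. Then $|d\Phi|_*\le|\Phi|(\frac14|\nabla\zeta_i|+B_i)$, and
\[
2\mu|d\Phi|_*\le\tfrac34\mu^2|\Phi|^2+\tfrac43\big(\tfrac14|\nabla\zeta_i|+B_i\big)^2\le\tfrac34\mu^2|\Phi|^2+\tfrac1{11}|\nabla\zeta_i|^2+16B_i^2 .
\]
Next, $|\nabla h|\le a(0.53|\nabla\psi|+C\xi\bar\psi)+\kappa^2$. Since $0.53^2/0.97<0.3$,
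\[
2\mu|\nabla h|\le0.97\mu^2a^2+\tfrac3{10}|\nabla\psi|^2+C\xi^2\bar\psi^2+2\mu^2\kappa^2 .
\]
We have $a\le|h|$ if $a<K\kappa/2$, and $0.97a^2\le0.98h^2+100K^2\kappa^2$ always. Combining these bounds with \eqref{Eq: curvature} gives
\begin{multline}\label{Eq: combined}
R_{f_2}+\mathcal V\ge\mathcal P+|\II_1|^2+|\II_2|^2-6\kappa^2-C\xi^2\bar\psi^2\\
+\inf_\mu\mu^2\Big(0.01|\Psi|^2-2n\kappa^2-100K^2\kappa^2\,\mathbf 1_{\{a\ge K\kappa/2\}}\Big).
\end{multline}
Note that where $r\le4$ and $\bar\psi\le1$ we have $a\ge H_0/e$, hence $|\Psi|\ge H_0/3$. Such points lie outside $\mathcal C$.

\medskip
{\it Case 1. The point is outside $\mathcal C$.} Either $a<K\kappa/2$ and $|\Psi|\ge K\kappa/2$, or $|\Psi|>K^2\kappa$. By the choice of $K$, the second line of \eqref{Eq: combined} is at least $0.005|\Psi|^2\ge7\kappa^2+0.002|\Psi|^2$. If $r\le4$, then $0.002|\Psi|^2\ge c$ or $\bar\psi>1$. In both cases the lemma follows after enlarging $C$.

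\medskip
{\it Case 2. The point is in $\mathcal C$.} Here $\mu=1$, and the second line of \eqref{Eq: combined} is at least $-101K^2\kappa^2$. If $r\le4$, then $\bar\psi>1$, so the term $c\xi^2$ is harmless. If $r\le3$, then also $\xi=1$, and enlarging $C$ absorbs the whole deficit. For $r\ge3$ it remains to show $\mathcal P\ge(101K^2+7)\kappa^2$.

Suppose first that $|x|_\infty>K^2+2$. As $|x_j|\le K^2+1$ for $j\ge3$, we have $|x_i-t_i|\ge K^2$ for $i=1$ or $2$. Hence $\mathcal P\ge K^4\kappa^2/2$, which is enough.

Otherwise $\rho=1$. From $a\ge\kappa$ and $\eta=1$ we get
\[
e^\psi\le\kappa^{-1/20}(H_0/\kappa)^{1/0.53}\le C\kappa^{-1.94}.
\]
By the inequality of arithmetic and geometric means, $\mathcal P\ge(\kappa^4e^{-\psi})^{1/3}\ge c\,\kappa^{1.98}$. This exceeds $(101K^2+7)\kappa^2$ for small $\kappa$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{Thm: main}}
By Lemmas \ref{Lem: index} and \ref{Lem: hypotheses}, inequality \eqref{Eq: ground} and Lemma \ref{Lem: pointwise}, there is a non-zero compactly supported $\chi$ on $\Xi$ with
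\begin{equation}\label{Eq: final}
\int\delta|\nabla\chi|^2+\big(\kappa^2+|\II_1|^2+|\II_2|^2+c\xi^2\big)\chi^2\le C\int\xi^2\bar\psi^2\chi^2 .
\end{equation}
Replace $\chi$ by $(\sum_{\gamma\in A}\chi^2\circ\gamma)^{1/2}$, regarded as a function on $\Sigma_2$. This preserves the zeroth order terms and does not increase the gradient term. So \eqref{Eq: final} holds on $\Sigma_2$.

Embed the compact region $M\cap\{r\le5\}$ isometrically in a Euclidean space. This immerses $\Sigma_2\cap\{r\le4\}$ with mean curvature at most $C(1+|\II_1|+|\II_2|)$. The Michael--Simon inequality \cite{MS73} gives
\[
\|\xi\chi\|^2_{L^{2k/(k-2)}}\le C\int|\nabla(\xi\chi)|^2+(1+|\II_1|^2+|\II_2|^2)\xi^2\chi^2 .
\]
By \eqref{Eq: collar}, $\int_{\{r\le4\}}\bar\psi^k\le k!\,\kappa^{1/20}\int_{\{r\le4\}}e^\psi\le C\kappa^{1/20}$. Put $\alpha=1/(10k)$. H\"older's inequality bounds the right side of \eqref{Eq: final} by
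\[
C\kappa^\alpha\int|\nabla\chi|^2+\big(|\II_1|^2+|\II_2|^2+\xi^2+|\nabla\xi|^2\big)\chi^2 .
\]
Finally $|\nabla\xi|^2\le C\xi^{2-2/q}$, and Young's inequality gives
\[
\kappa^\alpha\xi^{2-2/q}\le\kappa^{\alpha/2}\xi^2+\kappa^{\alpha(q+1)/2},\qquad\alpha(q+1)/2>2 .
\]
For small $\kappa$ the right side of \eqref{Eq: final} is therefore at most half of the left side. This forces $\chi=0$, a contradiction. \qed

\section{Proof of Corollary \ref{Cor: products} and Theorem \ref{Thm: rank two}}\label{Sec: applications}

\begin{proof}[Proof of Corollary \ref{Cor: products}]
The end of $Y\times\R^2$ is $N\times[0,\infty)$ with $N=Y\times\mathbb S^1$. This $N$ fibers over the same base, with fiber $F\times\mathbb S^1$, so Theorem \ref{Thm: main} applies. A closed nonpositively curved locally symmetric manifold is finitely covered by a manifold diffeomorphic to $\mathbb T^j\times B$, with $B$ of non-compact type \cite{Ebe83}. If $Y$ is not flat, then $B$ is a closed admissible base. If $Y$ is flat, so is $Y\times\R^2$.
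\end{proof}

For Theorem \ref{Thm: rank two} we recall some facts from \cite{BS73,BJ06}. Let $\mathbf G$ be a connected semisimple $\Q$-group with symmetric space $X$, and let $\Gamma$ be a neat arithmetic subgroup. For a proper parabolic $\Q$-subgroup $\mathbf P$, let $\mathbf L_{\mathbf P}$ be the adjoint group of its Levi quotient and $X'_{\mathbf P}$ the symmetric space of $\mathbf L_{\mathbf P}$.
\begin{itemize}
\item The image $\Lambda_{\mathbf P}$ of $\Gamma\cap\mathbf P$ in $\mathbf L_{\mathbf P}$ is neat and arithmetic. It is cocompact if $\mathbf P$ is minimal.
\item The face $e_{\mathbf P}$ of the Borel--Serre compactification of $\Gamma\backslash X$ is aspherical, with fundamental group $\Gamma\cap\mathbf P$. It fibers over $\Lambda_{\mathbf P}\backslash X'_{\mathbf P}$, and its closure fibers over the compactification of this base. The fiber is a nilmanifold bundle over a torus, and so it is hyperspherical.
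\item The cover $(\Gamma\cap\mathbf P)\backslash X$ is diffeomorphic to $e_{\mathbf P}\times\R^j$, where $j$ is the codimension of the face.
\item If $\mathbf G$ has $\Q$-rank one, the compactification is diffeomorphic to $\Gamma\backslash Z$. Here $Z$ is the complement of horoballs with disjoint closures, one for each $\mathbf P$, centered in the simplex at infinity of $\mathbf P(\R)$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{Thm: rank two}]
The curvature condition passes to covers. So we may assume that the manifold is a product of irreducible ones. By Margulis \cite{Mar91}, each factor is arithmetic or has real rank one. The $\Q$-rank is additive, and a non-compact factor of real rank one contributes one.

First suppose that the manifold is $\Gamma\backslash X$, with $\Gamma$ neat and arithmetic in a group $\mathbf G$ of $\Q$-rank two. Let $\mathbf P_0$ be a minimal parabolic $\Q$-subgroup.

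\medskip
{\it Case 1. $X'_{\mathbf P_0}$ is not a point.} Then $\Lambda_{\mathbf P_0}\backslash X'_{\mathbf P_0}$ is a closed admissible base, and Corollary \ref{Cor: products} applies to the cover $e_{\mathbf P_0}\times\R^2$.

\medskip
{\it Case 2. $X'_{\mathbf P_0}$ is a point.} Then the minimal parabolic $\Q$-subgroups of $\mathbf G$ are also minimal over $\R$. Let $\mathbf P$ be a maximal parabolic $\Q$-subgroup. The group $\mathbf L_{\mathbf P}$ has $\Q$-rank one, and its proper parabolic $\Q$-subgroups are again minimal over $\R$. Their unipotent radicals involve only the $\Q$-roots $\alpha$ and $2\alpha$, so they are at most two-step nilpotent. In a simple real group, the nilpotency class of the unipotent radical of a minimal parabolic subgroup is the height of the highest restricted root. Hence each irreducible factor of $X'_{\mathbf P}$ has rank one or root system $A_2$.

The simplices at infinity of these parabolic subgroups are chambers, and $\mathbf L_{\mathbf P}(\R)$ preserves factors and types. So the compactification of $\Lambda_{\mathbf P}\backslash X'_{\mathbf P}$ is a cusped admissible base.

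Let $N$ be the Borel--Serre boundary of $\Gamma\backslash X$, with its corners smoothed. It consists of the closures of the faces of codimension one, glued along the closed faces of codimension two. All faces are aspherical and $\pi_1$-injective in $\Gamma$. So $N$ is aspherical, and the closure of $e_{\mathbf P}$ is a submanifold as in Theorem \ref{Thm: main}. The end of $\Gamma\backslash X$ is $N\times[0,\infty)$, and Theorem \ref{Thm: main} applies.

\medskip
It remains to treat non-arithmetic factors. Suppose that the manifold is $M_1\times M_2$, with $M_1$ non-compact of real rank one. Then $M_2$ has $\Q$-rank one. After passing to a finite cover, $M_2$ is the interior of a compact aspherical manifold $\overline M_2$ whose boundary components are $\pi_1$-injective and hyperspherical. The same holds for $M_1$. So $N=\partial(\overline M_1\times\overline M_2)$ is aspherical. Theorem \ref{Thm: main} applies with $P$ the product of $\overline M_1$ and a component of $\partial\overline M_2$.

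Otherwise the manifold is $M_1\times M_2$, with $M_1$ closed and $M_2$ arithmetic of $\Q$-rank two. It is covered by $M_1\times e_{\mathbf P_0}\times\R^2$. Since $e_{\mathbf P_0}$ is hyperspherical, Corollary \ref{Cor: products} applies with base $M_1$.
\end{proof}

\appendix
\section{Simplices in symmetric cones}\label{App}

Projective simplices in $\mathrm{SL}_q(\R)/\mathrm{SO}(q)$ were used by Savage \cite{Sav82}. Bucher-Karlsson \cite{Buc07} found a gap in his volume estimate and treated $q=3$. Tamburelli \cite{Tam26} recently proved volume bounds for simplices in convex projective manifolds. We include a short proof of the form that we need.

\begin{proposition}\label{Prop: cone}
Let $\mathbb V$ be a simple Euclidean Jordan algebra of rank $q\ge2$, and let $X$ be the space of rays in its symmetric cone. The part of $X$ in the convex hull of $l$ rays of the closed cone has volume at most $C(\mathbb V,l)$.
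\end{proposition}
\begin{proof}
Let $m=\dim\mathbb V$. By the spectral theorem and Carath\'eodory's theorem, it suffices to consider $m$ linearly independent elements $c_1,\dots,c_m$ of rank one. Put $y(s)=\sum e^{s_i}c_i$. Let $w_i$ be the image of $e^{s_i}c_i$ under the automorphism of the cone, given by the quadratic representation of $y^{-1/2}$, that takes $y$ to the unit $\mathbf 1$. The invariant measure on the cone is $\det(y)^{-m/q}dy$. So the volume is a constant times
\[
\int_{\R^m/\R(1,\dots,1)}J\,ds,\qquad J=|w_1\wedge\dots\wedge w_m| .
\]

The tuples $(w_i)$ of elements of rank at most one in the closed cone with $\sum w_i=\mathbf 1$ form a compact semialgebraic set. The determinant is affine in the direction of a rank-one element, so
\[
\det\Big(\sum t_iw_i\Big)=\sum_{|I|=q}p_I\prod_{i\in I}t_i,\qquad p_I\ge0,\quad\sum p_I=1 .
\]
Write $s_I=\sum_{i\in I}s_i$. Call a family $\mathcal F$ of $q$-sets \emph{spanning} if $s_I$ is independent of $I\in\mathcal F$ only for constant $s$. Let $\mathcal Q=\sum_{\mathcal F}\prod_{I\in\mathcal F}p_I$, summed over the spanning families.

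We claim that $\mathcal Q=0$ implies $J=0$. If $\mathcal Q=0$, there is a non-constant $\sigma\in\R^m$ such that $\sigma_I$ is the same for all $I$ with $p_I>0$. Then $\log\det(\sum e^{t\sigma_i}w_i)$ is affine in $t$. Its second derivative at $t=0$ is $\frac12\sum_{i,j}(\sigma_i-\sigma_j)^2\langle w_i,w_j\rangle$, a sum of nonnegative terms. So $w_i\perp w_j$ whenever $\sigma_i\ne\sigma_j$.

The sum $e$ of the $w_i$ with largest $\sigma_i$ is therefore an idempotent, and each $w_i$ lies in one of the Peirce spaces $\mathbb V(e,1)$ and $\mathbb V(e,0)$. If $e\neq0,\mathbf 1$, these do not span $\mathbb V$. Otherwise some $w_i$ vanishes. This proves the claim.

By the \L ojasiewicz inequality \cite{BCR98}, $J\le C\mathcal Q^\alpha$ for some $\alpha>0$ depending only on $\mathbb V$. Along our simplex, $p_I=\gamma_Ie^{s_I}/\det y$ with constants $\gamma_I\ge0$. If all $\gamma_I$, $I\in\mathcal F$, are positive, then
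\[
\prod_{I\in\mathcal F}p_I\le\frac{\min_{\mathcal F}p_I}{\max_{\mathcal F}p_I}=\exp\Big(-\max_{I,I'\in\mathcal F}\big|s_I-s_{I'}+\log(\gamma_I/\gamma_{I'})\big|\Big).
\]
For spanning $\mathcal F$, the integral of the $\alpha$-th power of the right side over $\R^m/\R(1,\dots,1)$ is bounded independently of the $\gamma_I$. Summing over $\mathcal F$ completes the proof.
\end{proof}

\end{document}
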